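\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ve}{\varepsilon}
\newcommand{\vth}{\vartheta}
\newcommand{\p}{\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{A half-space Bernstein theorem for special Lagrangian equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the solutions of supercritical special Lagrangian equations in a half space with quadratic boundary values, under no growth assumption. Every solution is quadratic in the tangential variables. It is either a quadratic polynomial or a member of one of two families, of cubic and of exponential growth. The proof rotates the gradient graph so that the Hessian becomes bounded and the boundary becomes a free boundary, and then uses a Liouville theorem outside an unbounded convex set.
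\end{abstract}

\maketitle

\section{Introduction}

This paper solves the Bernstein problem for supercritical special Lagrangian equations in a half space. We write $x=(x',x_n)$ and, for a symmetric matrix $H$ of any size, $\Phi(H)=\sum_i\arctan\lambda_i(H)$. The notation $a\asymp b$ means $cb\le a\le Cb$ with positive constants $c$ and $C$.

\begin{theorem}\label{main}
Let $n\ge2$, let $\Theta>(n-2)\pi/2$, and let $P$ be a polynomial of degree at most two on $\R^{n-1}$. Suppose that $u\in C^\infty(\{x_n\ge0\})$ solves
\begin{equation}\label{SL}
\Phi(D^2u)=\Theta\quad\text{in }\{x_n>0\},\qquad u(x',0)=P(x').
\end{equation}
Then $u(\cdot,x_n)$ is a polynomial of degree at most two for every $x_n\geq0$. Moreover:
\begin{enumerate}
\item[(i)] Solutions exist if and only if $\Theta<\Phi(D^2P)+\pi/2$. In that case $u\mapsto q=u_n(\cdot,0)$ is a bijection from the set of solutions onto the set of concave polynomials of degree at most two with
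\[k:=\rank D^2q\le2.\]
\item[(ii)] If $k=0$, then $u$ is a quadratic polynomial. Otherwise, as $x_n\to\infty$,
\[u(0,x_n)\asymp x_n^3\quad\text{if }k=1,\qquad
\log u(0,x_n)\asymp x_n\quad\text{if }k=2.\]
\end{enumerate}
In particular, $u$ is a quadratic polynomial as soon as $\liminf_{x_n\to\infty}x_n^{-3}u(0,x_n)\le0$.
\end{theorem}

The solution is recovered from $P$ and $q$ through the ordinary differential equations \eqref{ODE}. Negative supercritical phases are covered by changing the sign of $u$.

The equation in \eqref{SL} says that the graph of $Du$ is a special Lagrangian submanifold of $\mathbb C^n$ \cite{HL82}. Examples with $k=1$ and $k=2$ are
\[\frac{x_1^2}{2(1+x_2)}+\frac{x_2^2}2+\frac{x_2^3}6
\qquad\text{and}\qquad
\frac{x_1^2+x_2^2}2\coth\frac{1+x_3}2+\sinh(1+x_3).\]
The first solves $\det D^2u=1$ (here $n=2$, $\Theta=\pi/2$) and appears in \cite{S14}. The second solves $\det D^2u=\Delta u$ (here $n=3$, $\Theta=\pi$). The theorem fails at the critical phase $(n-2)\pi/2$. For $n=2$ this is shown by $e^{x_1}\sin x_2$. For $n=3$, the solution $\frac12(x_1^2+x_2^2)e^{x_3}-\sinh x_3$, which is Warren's \cite{W16} in another normalization, has a strictly convex $q$.

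Yuan \cite{Y06} proved that entire solutions with supercritical phase are quadratic, and Li, Li and Yuan \cite{LLY20} obtained their asymptotics in exterior domains. Neither result needs a growth condition. In half spaces, Savin \cite{S14} proved a Liouville theorem for the Monge--Amp\`ere equation under growth $O(|x|^{3-\ve})$, and Jia, Li and Li \cite{JLL20} treated compact perturbations under quadratic growth. Recently Li and Liu \cite{LL26} obtained quadratic asymptotics for uniformly elliptic equations outside a bounded subset of a half space, again under quadratic growth. To our knowledge, \eqref{SL} had not been classified without a growth condition.

We take our strategy from \cite{LLY20}. There one rotates the gradient graph to bound the Hessian, as in \cite{Y02,Y06}, proves that the Hessian has a limit at infinity, and rotates back. A vertical limit plane is impossible, because it would confine the domain to a strip.

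Two things change in a half space. First, the rotated domain is unknown. In exchange, its boundary carries the full Cauchy data of a quadratic polynomial, so we arrive at an obstacle problem with an unbounded contact set. Second, vertical limits do occur. The contact set turns out to be a cylinder over a paraboloid in $\R^{k+1}$, and $x_n$ is a positive solution of the linearized equation outside it. This solution is bounded exactly when $k\ge3$, so the strip argument excludes only those ranks.

For the Laplacian, global solutions of the obstacle problem were classified by Eberle, Figalli and Weiss \cite{EFW25}. For convex operators, Eberle and Yu \cite{EY23} treated compact contact sets by means of \cite{LLY20}; see also \cite{CL26}. Section \ref{sec2} proves the statement that we need for unbounded contact sets. The plan of matching two solutions on a large ball and then ordering them comes from \cite{EFW25}. In place of their monotonicity formula we use the Harnack iteration of De Silva and Savin \cite{DS20}. Section \ref{sec3} contains the rotation and the model solutions. These are evolving quadrics in the sense of Joyce \cite{J01}, and prescribing their limit planes is analogous to prescribing the angles of Lawlor's necks \cite{L89}. Section \ref{sec4} treats slabs and the inverse harmonic Hessian equation.

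\section{Liouville theorems outside convex sets}\label{sec2}

Let $G$ be a convex, uniformly elliptic operator on symmetric $m\times m$ matrices, with $G(0)=0$. A \emph{global solution} is a function $v\ge0$ in $C^{1,1}(\R^m)$, with bounded Hessian, such that
\[G(D^2v)=\chi_{\{v>0\}}\quad\text{a.e.},\]
and whose contact set $\CC=\{v=0\}$ has interior points. We assume that $G$ is smooth near the closed convex hull of the Hessians of the solutions under consideration.

\begin{theorem}\label{liou}
Every global solution $v$ is convex. Suppose that $m\ge2$ and that $\CC$ is unbounded and contains no line. Let $K$ be the recession cone of $\CC$.
\begin{enumerate}
\item[(a)] There are $\eta\in(0,1)$ and a matrix $M\ge0$ with $G(M)=1$ such that
\begin{equation}\label{rate}
|Dv(x)-Mx|\le C(1+|x|)^{1-\eta}.
\end{equation}
Also $D^2v(x)\to M$ as $x\to\infty$ in any closed cone that meets $K$ only at $0$.
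\item[(b)] The cone $K$ is a ray, and $\ker M$ is the line containing it.
\item[(c)] If $v^*$ is another such solution with the same $M$ and $K$, then $v(x)=\lambda^2v^*((x-x_0)/\lambda)$ for some $\lambda>0$ and $x_0\in\R^m$.
\end{enumerate}
\end{theorem}

A \emph{subsolution} will mean a viscosity subsolution of Pucci's maximal equation. Besides the Harnack inequality and the Alexandrov--Bakelman--Pucci (ABP) estimate, we use three standard facts; see \cite{CC95,GT01}.
\begin{enumerate}
\item (Local maximum principle) A subsolution $z\ge0$ in $B_{3/4}$ satisfies $\sup_{B_{1/2}}z\le C\|z\|_{L^m(B_{3/4})}$.
\item (Hopf's estimate) Let $\ell$ be linear with $|D\ell|=1$, and let $z\ge0$ solve a uniformly elliptic equation $a^{ij}z_{ij}=0$ in $B_R\cap\{\ell>0\}$. If $|y|\le R/2$ and $\ell(y)\ge\ve R$, then $z\ge c(\ve)z(y)\ell/R$ in $B_{R/2}\cap\{\ell>0\}$.
\item (Evans--Krylov estimate) If $G(D^2z)=1$ in $B_1$, and $Q$ is a quadratic polynomial with $G(D^2Q)=1$, then $\|z-Q\|_{C^{2,\alpha}(B_{1/2})}\le C\|z-Q\|_{L^\infty(B_1)}$.
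\end{enumerate}

Let $w$ be a directional derivative $v_e$, or the difference $v-v^*$ of two global solutions. Outside the contact sets, $w$ solves $a^{ij}w_{ij}=0$, where respectively
\begin{equation}\label{coef}
(a^{ij})=DG(D^2v)\quad\text{or}\quad
(a^{ij})=\int_0^1DG\big(tD^2v+(1-t)D^2v^*\big)\,dt.
\end{equation}
Moreover, $w^+$ and $w^-=\max\{-w,0\}$ are subsolutions in $\R^m$. In the first case this holds because $v_e=0$ on $\CC$. In the second, $a^{ij}w_{ij}=\chi_{\{v>0\}}-\chi_{\{v^*>0\}}$ a.e., and this is nonnegative where $w>0$ and nonpositive where $w<0$.

\subsection{Limit of the Hessian}

Convexity is known \cite{C98,Lee98}; we recall the argument. Suppose that $\inf_{\{v>0\}}v_{ee}=-\mu<0$. Take a minimizing sequence $x_j$ and put $d_j=\dist(x_j,\CC)$. A subsequence of $d_j^{-2}v(x_j+d_jx)$ converges in $C^1_{loc}$ to some $\bar v\ge0$. The convergence is smooth in the component $U$ of $B_1\cup\{\bar v>0\}$ that contains $B_1$. Since $G$ is convex, $\bar v_{ee}$ is a supersolution of the linearized equation in $U$. It attains its minimum $-\mu$ at $0$, so $\bar v_{ee}\equiv-\mu$ in $U$. The maximal segment in $U$ through $0$ and parallel to $e$ is therefore bounded. At both of its ends $\bar v=0$, and hence $\bar v_e=0$. This contradicts $\bar v_{ee}=-\mu$.

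From now on $m\geq2$, and $\CC$ is unbounded and contains no line. Then $\{v>0\}$ is connected, $K\neq\{0\}$ contains no line, and $\CC/R\to K$ locally in the Hausdorff distance as $R\to\infty$. We can choose a unit vector $p$, a constant $c_0>0$, and the origin so that
\[\CC\subset\{p\cdot x\ge c_0|x|\}\setminus\{0\}.\]
Fix a unit vector $e^0\in K$, and put $x_R=-Re^0/2$.

\begin{lemma}\label{growth}
There is $\beta\in(0,1)$ such that, for each unit vector $e\in K$, the function $h=-v_e$ is positive in $\{v>0\}$ and
\[\sup_{B_R}h\le Ch(x_R)\le CR^{1-\beta}\qquad(R\ge1).\]
\end{lemma}

\begin{proof}
The convex function $v$ vanishes on a ray of direction $e$, so $h\ge0$. Since $\CC$ contains no line, $h\not\equiv0$, and so $h>0$ in $\{v>0\}$.

Put $\ell=-p\cdot x$ and $\Lambda=2/c_0$. The Harnack inequality gives
\begin{equation}\label{har}
h\asymp h(x_R)\quad\text{on }\{\ell\ge0,\ R/4\le|x|\le(\Lambda+1)R\}.
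\end{equation}
If $x\in B_R$, then $x-\Lambda Re$ belongs to this set, and $h(x)\le h(x-\Lambda Re)$ by convexity. This proves the first inequality.

Let $\omega(R)$ be the infimum of $h/\ell$ on $B_R\cap\{\ell>0\}$. Then $h(x_R)\ge cR\,\omega(R)$. By \eqref{har}, $h\ge c_1R\,\omega(R)$ on $\p B_{R/2}\cap\{\ell\ge0\}$, where we may take $c_1<1$. Choose a point $y$ on this half sphere with $\ell(y)=c_1R/2$, and apply Hopf's estimate to $h-\omega(R)\ell$. We obtain
\[\omega(R/2)\ge(1+c)\,\omega(R),\]
and hence $\omega(R)\le CR^{-\beta}$. Hopf's estimate for $h$ itself gives $h(x_R)\le CR\,\omega(R/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}(a)]
\emph{Step 1.} Suppose that $B_\rho(y)\subset\CC\cap B_R$, with $R\geq1$. Integrating $-v_{e^0}$ and using Lemma \ref{growth}, we find $0<v\le CR^{2-\beta}$ on $B_\rho(y-\Lambda Re^0)$. On this ball $\Delta v\ge c$, because $D^2v\geq0$ and $G(D^2v)=1$. Thus $\rho\le CR^{1-\beta/2}$. The volume of a convex body is at most its inradius times its surface area, so
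\begin{equation}\label{thin}
|\CC\cap B_R|\le CR^{m-\beta/2}.
\end{equation}
In particular, $K$ has empty interior.

\emph{Step 2.} Put $\eta=\beta/(4m)$ and
\[\mathcal E(R)=R^{-2}\inf_Q\|v-Q\|_{L^\infty(B_R)},\]
where $Q$ ranges over the quadratic polynomials with $G(D^2Q)=1$. This function is bounded for $R\ge1$. Let $G(D^2z)=1$ in $B_R$, with $z=v$ on $\p B_R$. By \eqref{thin} and the ABP estimate, $|v-z|\le CR^{2-2\eta}$. Approximating $z$ by its Taylor polynomial at $0$ and using the Evans--Krylov estimate, we get
\[\mathcal E(\kappa R)\le C\kappa^\alpha\mathcal E(R)+C_\kappa R^{-2\eta}\qquad(0<\kappa<1/2).\]
Fix $\kappa$ with $C\kappa^\alpha\le1/2$. Iteration along the radii $\kappa^{-j}R$ yields $\mathcal E(R)\le CR^{-2\eta}$.

Comparing the approximating polynomials at the radii $2^j$, we find $M$ with $G(M)=1$ and
\[|v(x)-\tfrac12x\cdot Mx|\le C(1+|x|)^{2-2\eta}.\]
Clearly $M\ge0$. Interpolation with the Hessian bound gives \eqref{rate}. On a compact subset of $\R^m\setminus K$, the function $R^{-2}v(Rx)$ solves $G=1$ for large $R$. It therefore converges there in $C^2$, which proves the last assertion.
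\end{proof}

\subsection{Propagation of a sign}

The next lemma carries approximate positivity from a large ball to a small one. Write $K_\delta=\{\dist(\cdot,K)\le\delta\}$.

\begin{lemma}\label{sign}
There are $\ve_0,\delta_0\in(0,1)$, depending only on $K$, $e^0$ and the ellipticity constants, with the following property. Let $r_1<r_2$, let $w$ be continuous, and let $w^-$ be a subsolution in $B_{r_2}$. Suppose that $w$ solves a uniformly elliptic equation $a^{ij}w_{ij}=0$ in $B_r\setminus K_{\delta_0r}$ for each $r\in[r_1,r_2]$. If
\begin{equation}\label{start}
w(x_{r_2})>0\quad\text{and}\quad\sup_{B_{r_2}}w^-\le\ve_0w(x_{r_2}),
\end{equation}
then
\[\sup_{B_{r_1}}w^-\le\frac{2r_1}{r_2}\sup_{B_{2r_1}}w^+.\]
\end{lemma}

\begin{proof}
It suffices to show that $w(x_{r/2})>0$, and that the ratio $\sup_{B_r}w^-/w(x_r)$ is halved when $r$ is halved, provided this ratio is at most $\ve_0$. Normalize so that $r=1$ and $w(x_1)=1$, and let $\ve=\sup_{B_1}w^-\le\ve_0$.

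Apply the Harnack inequality to $w+\ve$ near the segment from $x_1$ to $x_{1/2}$. It gives $w(x_{1/2})\ge a_0-\ve$, where $a_0>0$ is independent of $\delta_0$ once $\delta_0$ is small. Since $|K|=0$, we can fix $\delta>0$ with $C|K_\delta\cap B_1|^{1/m}\le a_0/4$, where $C$ is the constant in the local maximum principle.

The set $B_1\setminus K$ is star-shaped about $x_1$. Hence, if $\delta_0$ is small, Harnack chains give $w+\ve\ge a_1>0$ on $B_{3/4}\setminus K_\delta$. Take $\ve_0\le\min\{a_1,a_0/2\}$. Then $w^-=0$ on $B_{3/4}\setminus K_\delta$, and so
\[\sup_{B_{1/2}}w^-\le a_0\ve/4\le(\ve/2)\,w(x_{1/2}).\qedhere\]
\end{proof}

We verify \eqref{start} by blowing down. Let $W_j$ be locally uniformly bounded continuous functions such that $W_j^\pm$ are subsolutions and $\sup_{B_1}|W_j|=1$. Suppose that on each compact subset of $\R^m\setminus K$, for large $j$, they solve linear equations whose coefficients tend uniformly to $I$. Then a subsequence converges locally uniformly in $\R^m\setminus K$ to a harmonic function $W$. The local maximum principle and dominated convergence give
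\begin{equation}\label{limit}
\limsup_{j\to\infty}\,\sup_{B_r}W_j^\pm\le C\sup_{B_{2r}\setminus K}W^\pm\qquad(r>0).
\end{equation}
In particular $W\not\equiv0$. If $K$ is a ray and $m\ge3$, then $K$ is polar, and $W$ extends harmonically to $\R^m$.

\begin{proof}[Proof of Theorem \ref{liou}(b)]
Suppose that $K$ is not a ray. Then it has two distinct extreme rays, spanned by unit vectors $e$ and $e'$. Put $h=-v_e$ and $h'=-v_{e'}$. After relabeling, $h(x_R)\ge h'(x_R)$ along a sequence $R\to\infty$. By Lemma \ref{growth}, for a small fixed $\ve>0$ the function $w=h-\ve h'$ satisfies \eqref{start} with $r_2=R$ along this sequence. Lemma \ref{sign}, with any large $r_1$, gives $w\ge0$. Thus $v$ is nonincreasing in the direction $e-\ve e'$, so $e-\ve e'\in K$. This contradicts the extremality of $e$.

Clearly $K\subset\ker M$ and $M\ne0$, which finishes the proof for $m=2$. Let $m\ge3$. After a linear change of variables, $DG(M)=I$. Take $0\ne e\in\ker M$ and put $w=v_e\not\equiv0$. By \eqref{rate}, $|w|\le C(1+|x|)^{1-\eta}$.

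Fix $\gamma\in(1-\eta,1)$. For each large $R$, let $\rho$ maximize $r^{-\gamma}\sup_{B_r}|w|$ over $r\ge R$. The functions $w(\rho x)/\sup_{B_\rho}|w|$ are bounded by $\max\{1,|x|\}^\gamma$. By (a), they subconverge in the above sense to an entire harmonic function of sublinear growth, that is, to a nonzero constant. By \eqref{limit}, either $w$ or $-w$ satisfies \eqref{start} with $r_2=\rho$ along a sequence $\rho\to\infty$. Lemma \ref{sign} shows that $w$ has one sign, so $e$ or $-e$ lies in $K$.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{liou}(c)]
After a linear change of variables, $DG(M)=I$ and $e^0=-e_m$. Then $M=M'\oplus0$ with $M'>0$. The coordinate $x_m$ attains a maximum on each of the contact sets $\CC$ and $\CC^*$. Translating $v$ and $v^*$ separately, we arrange that
\[0\in\CC\cap\CC^*,\qquad\CC\cup\CC^*\subset\{x_m\le0\}.\]
Put $Q=\frac12x\cdot Mx$. Define $v^\lambda(x)=\lambda^2v(x/\lambda)$ for $0<\lambda\le1$ and $v^0=Q$, and define $v^{*\mu}$ likewise. For $\lambda>0$, the contact set of $v^\lambda$ is $\lambda\CC\subset\CC$. By \eqref{rate},
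\begin{equation}\label{unif}
|Dv^\lambda-Mx|\le C\lambda^\eta(1+|x|)^{1-\eta},
\end{equation}
and similarly for $v^{*\mu}$.

\emph{Step 1. Matching on $B_R$.} For $\tau\in\R^{m-1}\times\{0\}$ with $|\tau|\le R$, let $\mathcal I(\lambda,\mu,\tau)$ be the average over $B_R$ of
\[Dv^\lambda(x+\tau)-Dv^{*\mu}(x).\]
By \eqref{unif} and the divergence theorem,
\[\mathcal I=M\tau+O(R^{1-\eta}),\qquad \p_{\tau_i}\mathcal I=Me_i+O(R^{-\eta}).\]
For large $R$, the contraction principle gives a unique $\tau=\tau(\lambda,\mu)$ at which the first $m-1$ components of $\mathcal I$ vanish. It is continuous in $(\lambda,\mu)$, and $|\tau|\le CR^{1-\eta}$.

By Lemma \ref{growth}, the last component of $\mathcal I$ is positive at $(\lambda,\mu)=(1,0)$ and negative at $(0,1)$. It therefore vanishes at an interior point of the path $\max\{\lambda,\mu\}=1$. At this point, the function $w_R=v^\lambda(\cdot+\tau)-v^{*\mu}$ satisfies
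\begin{equation}\label{moment}
\int_{\p B_R}w_R\,x\,dS=0.
\end{equation}
If some $w_R$ vanishes identically, we are done. Assume that none does.

\emph{Step 2. Blow-down.} Fix $\gamma$ with $\max\{2-\eta,3/2\}<\gamma<2$. Let $\rho$ maximize $r^{-\gamma}\sup_{B_r}|w_R|$ over $r\ge R$, and put
\[W_R(x)=w_R(\rho x)\big/\sup_{B_\rho}|w_R|.\]
Then $|W_R(x)|\le\max\{R/\rho,|x|\}^\gamma$. Since $\tau/\rho\to0$ and $\lambda,\mu\le1$, part (a) shows that the coefficients \eqref{coef} for $W_R$ tend to $I$ locally uniformly off $K$. Along a subsequence, $R/\rho\to\sigma\in[0,1]$ and $W_R\to W\not\equiv0$. The limit is harmonic off $K$, and $|W|\le\max\{\sigma,|x|\}^\gamma$.

If $m\ge3$, then $W$ is affine. If $m=2$, note that $W_R^+$ vanishes on the ray $K-\tau/\rho$, and $W_R^-$ vanishes on $K$. Barriers in half discs on either side of these rays show that $W$ vanishes continuously on $K\setminus\{0\}$. Opening the slit by a square root and reflecting, we obtain
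\[W=\sum_{j=1}^3c_jr^{j/2}\sin(j\psi/2),\]
where $\psi\in(0,2\pi)$ is the angle measured from $K$.

In both cases $\sigma>0$, since otherwise $|W|\le|x|^\gamma$ would force $W\equiv0$. Thus \eqref{moment} gives $\int_{\p B_\sigma}Wx\,dS=0$. For $m\ge3$, it follows that $W$ is a nonzero constant. For $m=2$, it follows that $c_2=0$. Also $c_1\ne0$, because $W\not\equiv0$ and $\int_0^{2\pi}\sin(3\psi/2)\cos\psi\,d\psi\ne0$.

Exchange $w_R$ with $-w_R$ if necessary. In both cases, $W(x_\kappa)>0$ and $\sup_{B_{2\kappa}\setminus K}W^-=o(W(x_\kappa))$ as $\kappa\to0$. By \eqref{limit}, there is a fixed $\kappa>0$ such that $w_R$ satisfies \eqref{start} with $r_2=\kappa\rho$, for all large $R$ in the subsequence.

\emph{Step 3. Ordering.} Put $d_R=1+|\tau|$, so that $d_R/\rho\to0$. If $b$ is large and $r\ge bd_R$, both contact sets meet $B_r$ only inside $K_{\delta_0r}$. Lemma \ref{sign} therefore applies with $r_1=bd_R$. The functions $d_R^{-2}w_R(d_Rx)$ are locally uniformly bounded, so each of their limits is nonnegative.

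If $d_R\to\infty$ along a subsequence, one such limit is $\pm(Q(x+\xi)-Q(x))$, with a unit vector $\xi\perp e_m$. This function changes sign. Hence $\tau$ stays bounded, and we may assume that $(\lambda,\mu,\tau)$ converges. For the limiting parameters,
\[w=v^\lambda(\cdot+\tau)-v^{*\mu}\]
has one sign, and $\max\{\lambda,\mu\}=1$. Neither $\lambda$ nor $\mu$ is zero. Indeed, the zero set of a translate of $Q$ is a line, which can neither contain $\CC$ or $\CC^*$ nor be contained in them.

\emph{Step 4. Touching.} The two contact sets are now nested. Both lie in $\{x_m\le0\}$, and both meet $\{x_m=0\}$. So they share a point of this hyperplane, and there $w=0$ and $Dw=0$. Hopf's lemma gives $w=0$ in $\{x_m>0\}$. By the strong maximum principle, $w=0$ outside the larger contact set. That set is the convex hull of its boundary, so the two contact sets coincide. Hence $w\equiv0$.
\end{proof}

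\section{Proof of Theorem \ref{main}}\label{sec3}

Subtracting an affine function of $x'$, we assume that $P=\frac12x'\cdot A_0x'$. We consider smooth solutions of \eqref{SL} on $\R^{n-1}\times[0,T)$, where $0<T\le\infty$. Such a solution is called \emph{complete} if its gradient graph is closed in $\R^{2n}$. This is automatic when $T=\infty$.

We begin with an algebraic form of the equation. For a symmetric matrix $H=\left(\begin{smallmatrix}A&\zeta\\\zeta^T&z\end{smallmatrix}\right)$ with $z\in\R$,
\[\det(I+iH)=\det(I+iA)\big(1+iz+\zeta\cdot(I+iA)^{-1}\zeta\big).\]
The last factor has positive real part. By continuity from $\zeta=0$, its principal argument is $\Phi(H)-\Phi(A)$. Therefore $\Phi(H)=\Theta$ if and only if
\begin{equation}\label{alg}
|\varphi|<\pi/2\quad\text{and}\quad z=\tan\varphi+\zeta\cdot E\zeta,
\end{equation}
where
\[\varphi=\Theta-\Phi(A),\qquad E=(A+\tan\varphi\,I)(I+A^2)^{-1}.\]
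In particular, the condition $\Theta<\Phi(A_0)+\pi/2$ is necessary, and we assume it from now on. The inequality $\Theta-\Phi(A_0)>-\pi/2$ holds because $\Theta$ is supercritical.

\subsection{Rotation to an obstacle problem}

Write $\Theta=(n-2)\pi/2+n\vth$, so that $0<\vth<\pi/n$, and put $(\fc,\fs)=(\cos\vth,\sin\vth)$. Let $u$ be a complete solution. The angles $\theta_i=\arctan\lambda_i(D^2u)$ satisfy $\theta_i>-\pi/2+n\vth$. Hence
\begin{equation}\label{mono}
\fc I+\fs D^2u\ge\fs I,
\end{equation}
because this matrix has eigenvalues $\cos(\theta_i-\vth)/\cos\theta_i$. Following \cite{Y06,LLY20}, set
\[X=\fc x+\fs Du,\qquad Y=-\fs x+\fc Du.\]
Write $J(A)=(\fc I+\fs A)^{-1}$. Then $D_XY=\cot\vth\,I-\fs^{-1}J(D^2u)$ is symmetric and bounded, with eigenvalues $\tan(\theta_i-\vth)$. Thus $\Phi(D_XY)=(n-2)\pi/2$.

By \eqref{mono}, the map $x\mapsto X$ is an injective local diffeomorphism. It is proper by \eqref{mono} and completeness. It takes $\{x_n=0\}$ onto the entire graph
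\[\Sigma=\{((\fc I+\fs A_0)x',\ \fs q(x')):x'\in\R^{n-1}\},\qquad q=u_n(\cdot,0).\]
It therefore takes the interior onto one side $\Omega$ of $\Sigma$. The normal $J(D^2u)e_n$ of $\Sigma$ has positive last component, and its inner product with $\p X/\p x_n$ is $1$. So $\Omega$ is the upper side.

Put $M_0=\cot\vth\,I-\fs^{-1}(J(A_0)\oplus0)$. The field $M_0X-Y$ is a gradient $Dv$ on $\Omega$, and
\begin{equation}\label{dv}
\fs\,Dv=x-(J(A_0)X',0),\qquad
\fs\,D^2v=J(D^2u)-J(A_0)\oplus0.
\end{equation}
Thus $Dv=0$ on $\Sigma$, and $v_n=x_n/\fs>0$ in $\Omega$. Normalize $v=0$ on $\Sigma$, and extend $v$ by zero below $\Sigma$. Then $v\in C^{1,1}(\R^n)$ has bounded Hessian, $v\geq0$, and $\{v>0\}=\Omega$.

Define $f(H)$ by $\Phi(H-f(H)I)=(n-2)\pi/2$. This function is smooth, and $Df>0$. It is concave, because the set $\{\Phi\ge(n-2)\pi/2\}$ is convex \cite[Lemma 2.1]{Y06}. Since
\[\Phi(M_0)=\Phi(A_0)+\pi/2-n\vth>(n-2)\pi/2,\]
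we have $f(M_0)>0$. The operator
\[G(H)=1-f(M_0-H)/f(M_0)\]
is convex, $G(0)=0$, and $G(D^2v)=\chi_{\{v>0\}}$ a.e. We replace $G$ by the supremum of its tangent planes at the points of a large ball, whose interior contains all possible values of $D^2v$. This makes $G$ uniformly elliptic and does not change it in that ball.

Thus every complete solution $u$ gives a global solution $v$ in the sense of Section \ref{sec2}. The operator $G$ depends only on $\Theta$ and $A_0$.

\subsection{Solutions that are quadratic in $x'$}

Write $t=x_n$ and
\begin{equation}\label{ansatz}
u=\tfrac12x'\cdot A(t)x'+b(t)\cdot x'+g(t).
\end{equation}
By \eqref{alg}, such a function solves \eqref{SL} exactly when $|\varphi|<\pi/2$ and
\begin{equation}\label{ODE}
\ddot A=2\dot AE\dot A,\qquad
\ddot b=2\dot AE\dot b,\qquad
\ddot g=\tan\varphi+\dot b\cdot E\dot b,
\end{equation}
with $A(0)=A_0$, $b(0)=0$ and $g(0)=0$. Prescribing $\dot A(0)$, $\dot b(0)$ and $\dot g(0)$ is the same as prescribing $q$. If $\dot A(0)=0$, the solution is a quadratic polynomial.

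\begin{lemma}\label{ode}
Let $N_0=-\dot A(0)\ge0$ have rank $k\ge1$, and let $[0,T)$ be the maximal interval of existence for \eqref{ODE}. Then $T=\infty$ if and only if $k\le2$, and \eqref{ansatz} is a complete solution. As $t\to T$, the vector $\dot b$ stays bounded, $\ddot g\to\infty$, $\dot g/t\to\infty$, and $A(t)$ decreases to a matrix $B$ with
\[\Phi(B)=\Theta-\pi/2,\qquad\ker(A_0-B)=\ker N_0.\]
For large $t$, we have $g\asymp t^3$ if $k=1$ and $\log g\asymp t$ if $k=2$.
\end{lemma}

\begin{proof}
The equation for $A$ is closed and the other two are then linear or explicit, so $T$ is determined by $A$. The matrix $N=-\dot A$ satisfies $\dot N=-2NEN$. For fixed $\xi$, the vector $N\xi$ thus solves a linear equation. So $\ker N$ is constant and $N\ge0$. It follows that $A$ decreases and
\[\dot\varphi=\tr\big((I+A^2)^{-1}N\big)>0.\]
Since $\Phi(A)>\Theta-\pi/2$, each $\arctan\lambda_i(A)$ exceeds $-\pi/2+n\vth$. Hence $A$ is bounded in terms of $\Theta$ and $A_0$ alone, and it has a limit $B$. The identity $A_0-B=\int_0^TN\,dt$ gives the assertion on kernels.

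Let $V$ be the range of $N$, let $\pi_V$ be the orthogonal projection onto $V$, and put $S=(N|_V)^{-1}$. Then $\dot S=2\pi_VE|_V$, and
\[\frac d{dt}\log\det S=2\tr(NE)=2\dot\varphi\tan\varphi-\frac d{dt}\log\det(I+A^2).\]
So $\det S\,\det(I+A^2)\cos^2\varphi$ is constant, and
\begin{equation}\label{first}
\det S\asymp\sec^2\varphi.
\end{equation}

Suppose that $\sup\varphi<\pi/2$. Then $E$ is bounded, so $S$ is bounded on finite intervals. By \eqref{first}, so is $N$, and hence $T=\infty$. But \eqref{first} also gives $\tr N\ge c$, so $\dot\varphi\ge c'>0$, which is absurd. Therefore $\varphi\to\pi/2$, and $\Phi(B)=\Theta-\pi/2$.

Choose $t_0$ such that $\varphi\geq\pi/4$ and $E\asymp\tan\varphi\,I$ on $[t_0,T)$. Put $s(t)=1+\int_{t_0}^t\tan\varphi$. Then $S\asymp sI$ on $V$. By \eqref{first},
\[s\to\infty\quad\text{as }t\to T,\qquad\dot s\asymp s^{k/2}.\]
For large $t$ this gives $s\asymp t^2$ if $k=1$ and $\log s\asymp t$ if $k=2$, with $T=\infty$ in both cases. If $k\ge3$, it gives $T<\infty$.

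Write $\dot b(0)=b^\perp+N_0\xi_0$, with $b^\perp\in\ker N_0$ and $\xi_0\in V$. Differentiation verifies that
\[\dot b(t)=b^\perp+N(t)\Big(\xi_0-2\int_0^t\pi_VEb^\perp\Big).\]
This is bounded, because $|N|\le C/s$ and $\int_0^t|E|\le Cs$. Hence $\ddot g\asymp\tan\varphi$ and $\dot g\asymp s$ near $T$, which gives all the assertions on $g$. Finally,
\[u_n=-\tfrac12x'\cdot Nx'+\dot b\cdot x'+\dot g\to\infty\quad\text{as }t\to T,\]
locally uniformly in $x'$. So the solution is complete.
\end{proof}

\begin{lemma}\label{onto}
Every symmetric matrix $B\le A_0$ with $\Phi(B)=\Theta-\pi/2$ is the limit in Lemma \ref{ode} for some $N_0$.
\end{lemma}

\begin{proof}
Since $\Phi(A_0)>\Phi(B)$, the range $V$ of $A_0-B$ is nonzero. Let $\mathcal S$ be the compact convex set of matrices $N_0\ge0$ with trace one and range contained in $V$. Denote the corresponding limit by $B(N_0)$.

For small $\ve>0$, let $t_\ve$ be the time at which $\varphi=\pi/2-\ve$. Since $\dot\varphi>0$, the matrix $A(t_\ve)$ depends continuously on $N_0$. Uniformly on $\mathcal S$,
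\[|A(t_\ve)-B(N_0)|\le\int_{t_\ve}^T\tr N\,dt\le C\int_{t_\ve}^T\dot\varphi\,dt=C\ve.\]
Hence
\[\Psi(N_0)=\frac{A_0-B(N_0)}{\tr(A_0-B(N_0))}\]
is a continuous map of $\mathcal S$ to itself.

This map preserves kernels. The linear homotopy from $\Psi$ to the identity therefore preserves the relative boundary of $\mathcal S$, which consists of the matrices of rank less than $\dim V$. By degree theory, $\Psi$ is onto. Thus $A_0-B(N_0)=a(A_0-B)$ for some $N_0$ and some $a>0$. Since $\Phi(B(N_0))=\Phi(B)$ and $\Phi$ is strictly monotone, $a=1$.
\end{proof}

\subsection{Classification}

Let $u$ be a complete solution on $\R^{n-1}\times[0,T)$, and let $v$ be the associated global solution.

\emph{Step 1.} By Theorem \ref{liou}, $v$ is convex. Let $L$ be the largest linear subspace along which its contact set $\CC$ is invariant. Then $v$ is constant along $L$, and $e_n\notin L$.

If $\dim L=n-1$, then $v$ depends on one variable, and the equation makes it quadratic in $\Omega$. By \eqref{dv}, $u$ is a quadratic polynomial. Also $T=\infty$, since $x_n=\fs v_n$ is unbounded.

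Assume now that $\dim L\le n-2$. Choose a complement $Z$ of $L$ that contains $e_n$, and let $\Pi$ be the projection onto $Z$ along $L$. The restriction of $v$ to $Z$ is a global solution for the operator $H\mapsto G(\Pi^TH\Pi)$. Its contact set contains no line and has $-e_n$ in its recession cone. Theorem \ref{liou}(a) and (b) provide a matrix $M\ge0$ on $\R^n$ such that
\[G(M)=1,\qquad\ker M=L\oplus\R e_n,\]
and $D^2v(X)\to M$ as $|X|\to\infty$ with $X/|X|\to e_n$.

\emph{Step 2.} Since $M\geq0$ and $Me_n=0$, we can write
\[\fs M=\big(J(B)-J(A_0)\big)\oplus0,\qquad B\le A_0,\quad\fc I+\fs B>0.\]
The equation $G(M)=1$ says that $\Phi(M_0-M)=(n-2)\pi/2$, that is, $\Phi(B)=\Theta-\pi/2$. From $J(B)-J(A_0)=\fs J(B)(A_0-B)J(A_0)$ we get
\[\ker M=(\fc I+\fs A_0)\ker(A_0-B)\times\R.\]
Therefore, for some $b_0\in\ker(A_0-B)$,
\[L=\{((\fc I+\fs A_0)\xi,\ \fs\,b_0\cdot\xi):\xi\in\ker(A_0-B)\}.\]

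Choose $N_0$ by Lemma \ref{onto}. Let $u^*$ be the complete solution \eqref{ansatz}, defined for $0\le t<T^*$, with
\[u_n^*(x',0)=-\tfrac12x'\cdot N_0x'+b_0\cdot x'.\]
Let $v^*$ be its associated global solution. Since $\ker N_0=\ker(A_0-B)$, the description of $\Sigma$ shows that $v^*$ has the same subspace $L$ as $v$.

It also has the same matrix $M$. To see this, follow the points $x=(0,t)$ as $t\to T^*$. Their images are $X=(\fs b(t),\fc t+\fs\dot g(t))$. By Lemma \ref{ode}, $|X|\to\infty$ and $X/|X|\to e_n$. At these points
\[D^2u^*=\begin{pmatrix}A&\dot b\\\dot b^T&\ddot g\end{pmatrix},\]
where $A\to B$, the vector $\dot b$ is bounded, and $\ddot g\to\infty$. Hence $J(D^2u^*)\to J(B)\oplus0$, and \eqref{dv} gives $D^2v^*\to M$.

\emph{Step 3.} Apply Theorem \ref{liou}(c) in $Z$. It gives
\[v(X)=\lambda^2v^*((X-X_0)/\lambda).\]
By \eqref{dv} and the identity $\fs Du=X-\fc x$, it follows that $T=\lambda T^*$ and
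\[Du(x)=\lambda Du^*((x-x_0)/\lambda)+\text{const},\qquad x_0=(J(A_0)X_0',0).\]
Thus $u$ has the form \eqref{ansatz}, and $D^2q=-N_0/\lambda\le0$.

\emph{Step 4.} Suppose that $T=\infty$. If $\rank N_0\ge3$, Lemma \ref{ode} would confine the domain of $u$ to the strip $\{0\le x_n<\lambda T^*\}$ of finite width. Hence $k\le2$. The polynomial $q$ determines $u$, by uniqueness for \eqref{ODE}. Conversely, every concave $q$ of degree at most two with $k\le2$ arises from a solution in the half space: use Lemma \ref{ode} if $k\geq1$, and a quadratic polynomial if $k=0$. Since $u(0,t)=g(t)$, the same lemma gives the growth rates. This proves Theorem \ref{main}. \qed

\section{Further perspectives}\label{sec4}

The ranks excluded in Theorem \ref{main} account for the complete solutions on slabs. Steps 1--3 above did not assume $T=\infty$. Together with Lemma \ref{ode}, they prove the following result.

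\begin{theorem}
Let $(n-2)\pi/2<\Theta<\Phi(D^2P)+\pi/2$. Consider the smooth solutions of \eqref{SL} on slabs $\R^{n-1}\times[0,T)$, with any finite $T$, whose gradient graphs are closed. Each of them is quadratic in $x'$. The map $u\mapsto u_n(\cdot,0)$ is a bijection from these solutions onto the concave quadratic polynomials whose Hessians have rank at least three. In particular, there are none when $n\le3$.
\end{theorem}

For the inverse harmonic Hessian equation, whose exterior problem was solved in \cite{LLY20}, the same reduction leads to the classical obstacle problem. There we can use the theorem of Eberle, Figalli and Weiss \cite[Theorem 1.1]{EFW25}. It states that if $v\ge0$ solves $\Delta v=\chi_{\{v>0\}}$ in $\R^n$, and $\{v=0\}$ has interior points, then this set is a half space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid.

\begin{theorem}
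Let $u$ be smooth in $\{x_n\ge0\}$, with $D^2u>0$ and
\[\sum_{i=1}^n\frac1{\lambda_i(D^2u)}=1.\]
If $u(\cdot,0)$ is a quadratic polynomial, then so is $u(\cdot,x_n)$ for every $x_n>0$.
\end{theorem}

\begin{proof}
We may assume that $u(x',0)=\frac12x'\cdot A_0x'$. For a positive definite matrix $H$ with blocks $A,\zeta,z$ as before, the equation $\tr H^{-1}=1$ reads
\begin{equation}\label{inv}
z=\psi^{-1}+\zeta\cdot(A^{-1}+\psi^{-1}A^{-2})\zeta,\qquad\psi=1-\tr A^{-1}>0.
\end{equation}

Since $D^2u>I$, the argument of Section \ref{sec3} applies with $(\fc,\fs)=(0,1)$. The map $X=Du$ takes the open half space onto the region above $\Sigma=\{(A_0x',q(x'))\}$. If $\bar u$ is the Legendre transform of $u$, then $v=\bar u-\frac12X'\cdot A_0^{-1}X'$ vanishes on $\Sigma$ together with its gradient, and $v_n=x_n$. Extended by zero, $v$ is nonnegative and solves
\[\Delta v=(1-\tr A_0^{-1})\chi_{\{v>0\}}.\]
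Its contact set contains vertical rays but no vertical line. By \cite{EFW25}, it is a half space, or a paraboloid or cylinder over one whose defining polynomial is affine in $X_n$. So $q$ has degree at most two.

By \eqref{inv}, the form \eqref{ansatz} again reduces the equation to ordinary differential equations. They give a solution $u^*$ near the origin with the same Cauchy data as $u$. The difference of the two Legendre transforms is harmonic and has zero Cauchy data on an open piece of $\Sigma$, so it vanishes near that piece. Hence $u=u^*$ near the origin. Since $u$ is analytic in $\{x_n>0\}$, its third derivatives in $x'$ vanish everywhere.
\end{proof}

\begin{thebibliography}{EFW25}

\bibitem[C98]{C98} L. A. Caffarelli, The obstacle problem revisited, J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem[CC95]{CC95} L. A. Caffarelli and X. Cabr\'e, \emph{Fully nonlinear elliptic equations}, American Mathematical Society, 1995.

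\bibitem[CL26]{CL26} Y. Cao and D. Li, Global solutions to the fully nonlinear obstacle problem, arXiv:2610.15313.

\bibitem[DS20]{DS20} D. De Silva and O. Savin, A short proof of boundary Harnack principle, J. Differential Equations 269 (2020), 2419--2429.

\bibitem[EFW25]{EFW25} S. Eberle, A. Figalli and G. S. Weiss, Complete classification of global solutions to the obstacle problem, Ann. of Math. (2) 201 (2025), 167--224.

\bibitem[EY23]{EY23} S. Eberle and H. Yu, Solutions to the nonlinear obstacle problem with compact contact sets, arXiv:2305.19963.

\bibitem[GT01]{GT01} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem[HL82]{HL82} R. Harvey and H. B. Lawson, Calibrated geometries, Acta Math. 148 (1982), 47--157.

\bibitem[JLL20]{JLL20} X. Jia, D. Li and Z. Li, Asymptotic behavior at infinity of solutions of Monge--Amp\`ere equations in half spaces, J. Differential Equations 269 (2020), 326--348.

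\bibitem[J01]{J01} D. Joyce, Constructing special Lagrangian $m$-folds in $\mathbb C^m$ by evolving quadrics, Math. Ann. 320 (2001), 757--797.

\bibitem[L89]{L89} G. Lawlor, The angle criterion, Invent. Math. 95 (1989), 437--446.

\bibitem[Lee98]{Lee98} K.-A. Lee, \emph{Obstacle problems for the fully nonlinear elliptic operators}, Ph.D. thesis, New York University, 1998.

\bibitem[LLY20]{LLY20} D. Li, Z. Li and Y. Yuan, A Bernstein problem for special Lagrangian equations in exterior domains, Adv. Math. 361 (2020), 106927.

\bibitem[LL26]{LL26} D. Li and R. Liu, Liouville type theorems for fully nonlinear elliptic equations in exterior domains in half spaces, arXiv:2605.28199.

\bibitem[S14]{S14} O. Savin, A localization theorem and boundary regularity for a class of degenerate Monge--Amp\`ere equations, J. Differential Equations 256 (2014), 327--388.

\bibitem[W16]{W16} M. Warren, Nonpolynomial entire solutions to $\sigma_k$ equations, Comm. Partial Differential Equations 41 (2016), 848--853.

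\bibitem[Y02]{Y02} Y. Yuan, A Bernstein problem for special Lagrangian equations, Invent. Math. 150 (2002), 117--125.

\bibitem[Y06]{Y06} Y. Yuan, Global solutions to special Lagrangian equations, Proc. Amer. Math. Soc. 134 (2006), 1355--1358.

\end{thebibliography}

\end{document}
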